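# Inertia has open image: a sharp form of Igusa's theorem for overconvergent F-isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inertia acts on the generic slope pieces of an overconvergent F-isocrystal. We prove that its image is always open in its Zariski closure, and we compute its Lie algebra. At an isoclinic point the answer depends only on the global monodromy group and its Newton cocharacter. For reductive monodromy we treat every point, including boundary points. We deduce a necessary and sufficient condition for inertia to have finite index in the decomposition group. Under a natural condition, inertia at a single point has finite index in the global monodromy, with no semisimplicity assumption on Frobenius.

## 1. Introduction

### 1.1 Previous results

Igusa [Ig] proved that inertia at a supersingular point of the modular curve acts on the generic $p$-adic Tate module through all of $\mathbb Z_p^\times$. This has been extended in three directions.

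* **Special families.** Large local monodromy is known for one-dimensional formal groups (Chai [Ch]), and for universal or specially constructed deformations of $p$-divisible groups (Tian [Ti], Lau [La], Achter–Norman [AN]).
* **Finite index.** Bhatnagar [Bh, Theorem 1.3] considers algebraic, $p$-plain overconvergent F-isocrystals with semisimple Frobenii. Her conclusion is that, at an isoclinic point, inertia has finite index in the image of the decomposition group on a unit-root subobject (see Remark 1 on the hypotheses). The image is not computed. For exceptional Shimura varieties the result is conditional on Frobenius semisimplicity.
* **Algebraic monodromy groups.** D'Addezio [DA23] proved Crew's parabolicity conjecture. D'Addezio and van Hoften [DvH] computed the local monodromy group where the slopes are constant. Jiang and Shankar [JS] proved a punctual monodromy theorem for generically ordinary curves in GSpin Shimura varieties, which globalises formal special endomorphisms. Monodromy beyond constant slopes is proposed as a research project in [DA26].

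We determine the image of inertia itself, up to finite index.

### 1.2 Notation

Let $k$ be algebraically closed of characteristic $p$. Put
$$K=k((t)),\qquad I=\operatorname{Gal}(K^{\rm sep}/K),\qquad \Lambda=\mathbb Q_p^{\rm ur},\qquad B=W(\bar K)[1/p].$$
Let $\mathcal R$ be the Robba ring, $E^\dagger$ the bounded Robba ring, and $E$ the $p$-adic completion of $E^\dagger$. We use the Frobenius $\sigma(t)=t^p$ and embed $E$ in $B$ by $t\mapsto[t]$. A *module* means a $(\varphi,\nabla)$-module.

For a module $M$ over $E^\dagger$ or $E$, set
$$V=\omega(M)=\bigoplus_{s\in\mathbb Q}V_s,\qquad V_s=\{v\in M\otimes B:\ \varphi^nv=p^{ns}v\text{ for all sufficiently divisible }n\}.$$
By Dieudonné–Manin, $V$ is a $\Lambda$-form of $M\otimes B$. Its grading defines the fractional *Newton cocharacter* $\nu$.

Let $J$ be the algebraic group over $\mathbb Q_p$ of automorphisms of the isocrystal $M\otimes B$, so that $J_\Lambda=\prod_s\mathrm{GL}(V_s)$. The Galois action on $B$ gives
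$$\rho:I\to J(\mathbb Q_p),\qquad \mathfrak i:=\operatorname{Lie}\rho(I)\otimes_{\mathbb Q_p}\Lambda\subset\operatorname{End}(V).$$
The representation $\rho$ records all slope pieces at once. The unit-root representations of [Bh] occur in $V_0$.

As in [DA23, §3], we form monodromy groups in categories of $F^\infty$-isocrystals: morphisms and subobjects need only respect some power of $\varphi$. These categories are Tannakian over $\Lambda$, with fibre functor $\omega$.

Let $H\subset \mathrm{GL}(V)$ be an algebraic group containing the image of $\nu$. Its Lie algebra is graded, $\mathfrak h=\bigoplus\mathfrak h_s$. We write $H_0$ for the centraliser of $\nu$, and $H_{<0},H_{>0}$ for the unipotent groups with Lie algebras $\mathfrak h_{<0},\mathfrak h_{>0}$. We put $H_{\le0}=H_0H_{<0}$ and $H_{\ge0}=H_0H_{>0}$.

Let $N(H)$ be the group generated by $H_{<0}$ and $H_{>0}$. Its Lie algebra is the ideal
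$$\mathfrak h_{<0}\oplus\sum_{s>0}[\mathfrak h_{-s},\mathfrak h_s]\oplus\mathfrak h_{>0}.$$
If $H^\circ$ is reductive, $N(H)$ is the product of the simple factors on which $\nu$ acts non-trivially.

### 1.3 Results

**Theorem A (open image).** *Let $M$ be any module over $E^\dagger$, with monodromy group $H$. Then*
$$\mathfrak i=\sum_{s>0}[\mathfrak h_{-s},\mathfrak h_s]=\operatorname{Lie}N(H)_0 .$$
*In particular, $\rho(I)$ is open in the $\mathbb Q_p$-points of its Zariski closure in $J$.*

This is an equal characteristic analogue of Sen's openness theorem for Hodge–Tate representations [Se]. It excludes images such as $\{(u,u^a):u\in 1+p\mathbb Z_p\}$ with $a\in\mathbb Z_p\setminus\mathbb Q$, which Zariski closures cannot detect.

Next let $X$ be a smooth connected $k$-variety with function field $\kappa$. Let $\mathcal M$ be an overconvergent F-isocrystal on $X$, with monodromy group $G$. An *arc* is a $k$-embedding $\gamma:\kappa\to K$. It gives a module $M=\gamma^*\mathcal M$ over $E^\dagger$, with $H\subset G$.

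The module $M$ has a *limit fibre* $\psi(M)$, an F-isocrystal over $k$ with Newton cocharacter $\nu_\psi$ (see §2). If the arc is centred at a point $x$ to which $\mathcal M$ extends, then $\psi(M)=\mathcal M_x$. In the setting of [Bh], $X$ is a smooth open subset of a Newton stratum, and $x$ is any point of its closure.

Call $\gamma$ *non-Pfaffian* if $\Omega^1_{\kappa^{\rm sep}/k}\to K^{\rm sep}dt$ is injective. If $X$ is a curve, the completion of $\kappa$ at any place is such an arc. In higher dimension such arcs pass through every point, and over a finite field almost every arc through a smooth point is non-Pfaffian (§6.1).

**Theorem B (computation of inertia).** *Let $\gamma$ be non-Pfaffian.*

1. *If $\psi(M)$ is isoclinic, then $N(H)=N(G)$ and*
$$\mathfrak i=\sum_{s>0}[\mathfrak g_{-s},\mathfrak g_s].$$
2. *Let $\psi(M)$ be arbitrary, and suppose $G^\circ$ is reductive. Over $\bar{\mathbb Q}_p$ there is a Borel pair of $G^\circ$, making $\nu$ dominant, with the following property. Replace $\nu_\psi$ by its dominant conjugate and write $\nu-\nu_\psi=\sum c_\alpha\alpha^\vee$ in simple coroots. Let $\mathfrak m$ be the standard Levi subalgebra with simple roots $\{\alpha:c_\alpha\ne0\}$. Then*
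$$\mathfrak i=\sum_{s>0}[\mathfrak g_{-s},\mathfrak m_s].$$

The Borel pairs making $\nu$ dominant are conjugate under the centraliser of $\nu$. So in (2) the two Newton points determine $\mathfrak i$ up to conjugacy.

Now suppose $k=\bar{\mathbb F}_q$ and $M$ comes from $K_0=\mathbb F_q((t))$, where $q=p^n$. Then $I$ is the inertia subgroup of $\Gamma=\operatorname{Gal}(K_0^{\rm sep}/K_0)$. After a finite extension of $K_0$, the limit fibre is defined over $\mathbb F_q$ and all slopes lie in $\frac1n\mathbb Z$. The action of $\Gamma$ on the spaces $\{\varphi^n=q^s\}$ extends $\rho$ to $\Gamma\to J(\mathbb Q_p)$. Let $\Phi$ be the *normalised Frobenius* of $\psi(M)$, equal to $q^{-s}\varphi^n$ on the part of slope $s$.

**Theorem C (finite index, for every arc).** *The index $[\rho(\Gamma):\rho(I)]$ is finite if and only if a positive power of $\Phi$ lies in $N(H)$. On the unit-root part $V_0$, the index is finite as soon as a positive power of $\Phi$ lies in $N(H)\cdot\operatorname{im}(\nu_\psi)$.*

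**Corollary D (one point gives the global monodromy).** *Let $X$, $\mathcal M$ and the non-Pfaffian arc $\gamma$ be defined over $\mathbb F_q$, and let $\kappa_0$ be the function field over $\mathbb F_q$. Suppose that $\mathcal M$ is semisimple, that $\psi(M)$ is isoclinic, and that $\nu$ acts non-trivially on every simple factor of the arithmetic monodromy group $G^{\rm ar}$.*

*Then $\rho(I)$ has finite index in $\rho(\operatorname{Gal}_\kappa)$. If moreover $(G^{\rm ar})^\circ$ is semisimple, or the eigenvalues of $\Phi$ are roots of unity, then $\rho(I)$ has finite index in $\rho(\operatorname{Gal}_{\kappa_0})$, and hence in $\rho(\Gamma)$.*

No Frobenius element is assumed semisimple.

**Example 1.** Take any generically ordinary family of $g$-dimensional abelian varieties over a curve, with $G=\mathrm{GSp}_{2g}$. At a fibre of $p$-rank $f$, Theorem B(2) gives $[\mathfrak m,\mathfrak m]=\mathfrak{sp}_{2(g-f)}$ and $\dim\mathfrak i=g(g-f)$. So inertia is open in the group of automorphisms of the Tate module that act trivially on its unramified quotient of rank $f$. At every point of $p$-rank zero, inertia is open in $\mathrm{GL}_g(\mathbb Z_p)$.

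**Example 2.** On the special fibres of the Shimura varieties treated in [HKKP], which include exceptional ones, the adjoint F-isocrystal has full monodromy [HKKP, Proposition 4.3.1]. Suppose the generic Newton point is non-trivial in each simple factor. Then Corollary D applies to almost every arc through every basic point, without the semisimplicity assumption of [Bh, Corollary 1.5]. For split $E_6$ with $\mu$-ordinary generic point, inertia is open in the 46-dimensional Levi subgroup of type $D_5$.

**Remark 1.** The proof of [Bh, Theorem 1.3] uses that Frobenius has finite order on the unit-root objects generated by $\mathcal M_x$. Equivalently, a power of $\Phi$ lies in $\operatorname{im}(\nu_\psi)$. With this hypothesis, that theorem is a special case of Theorem C.

The hypothesis holds for supersingular abelian varieties, but it does not follow from the assumptions printed in [Bh]. Let $\mathcal H$ be the F-isocrystal of the universal elliptic curve. Let $\mathcal L$ be constant of rank one, with Frobenius the unit root of an ordinary elliptic curve over $\mathbb F_p$. Then $\mathcal H\oplus(\mathcal H\otimes\mathcal L)$ is algebraic and $p$-plain, has semisimple Frobenii, and is isoclinic at supersingular points. The ratio of its two unit-root characters is unramified of infinite order, so the index is infinite.

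**Methods and credit.** The main new step is to differentiate a hypothetical $p$-adic relation among logarithms of Galois characters, using derivations of $E$ over $E^\dagger$. The derivations are modelled on the exponential derivations of Kirby [Ki]. Our use of the Maurer–Cartan equation is inspired by the proof of Ax–Schanuel in [BCFN]. Lemma 2 is a variant of de Jong's reverse filtration [dJ]. Lemma 3 is the local parabolicity theorem of [DA23] and [Bh, §3]. Lemma 6 follows the strategy of [DvH, §3], and is related to the use of formal loops in [JS].

## 2. Standard facts

Let $\breve E\subset B$ be the completed maximal unramified extension of $E$. Let $P\subset H$ be the monodromy group of $M_E=M\otimes E$.

**(F1)** (Katz [Ka].) Modules over $E$ have an increasing slope filtration. Isoclinic modules of a given slope correspond, through $\omega$, to representations of $I$. For such a module, the vectors of $\omega$ are horizontal and defined over $\breve E$. Hence $P=U\rtimes L\subset H_{\le0}$, where $U=P_{<0}$, and $L=P_0$ is the Zariski closure of the group generated by $\rho(I)$ and the image of $\nu$.

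**(F2)** (Tsuzuki [Ts].) For an isoclinic module over $E^\dagger$, the group $\rho(I)$ is finite. If it is trivial, the module is constant.

**(F3)** (André, Kedlaya, Mebkhout; see [Ke].) After a finite separable extension of $K$,
$$\psi(M')=(M'\otimes\mathcal R[\log t])^{\nabla=0}$$
is an exact tensor functor from $\langle M\rangle$ to $F^\infty$-isocrystals over $k$. The operator $d/d\log t$ lowers slopes by one, so the part of lowest slope lies in $M'\otimes\mathcal R$. For a module coming from $k[[t]]$, Dwork's trick identifies $\psi$ with the special fibre.

**(F4)** (Parabolicity.) The monodromy group of $\mathcal M$ over $\operatorname{Spec}\kappa$ is $G_{\le0}$. Indeed, shrinking $X$ does not change $G$ [Ke07, §5]. Where the slopes are constant, the convergent monodromy group is $G_{\le0}$ [DA23, Proposition 4.3.2]. Passing to the generic point creates no new subobjects [DvH, §3.2].

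By the Taylor isomorphism, these constructions do not depend on the uniformiser. A finite separable extension of $K$ replaces $H$, $P$ and $\rho(I)$ by subgroups of finite index. It preserves the non-Pfaffian condition. We make such extensions freely.

In particular, we assume that the Zariski closure of $\rho(I)$ is connected. Then $L$ is connected. So is $H$: a representation of $H/H^\circ$ is unit-root with trivial $\rho$, hence trivial by (F2).

We fix an isomorphism of fibre functors $\omega\cong\omega\circ\psi$ on $\langle M\rangle$ over $\bar{\mathbb Q}_p$. Through it, $\nu_\psi$ becomes a fractional cocharacter of $H$, and $\Phi$ becomes an automorphism of $V\otimes\bar{\mathbb Q}_p$. Both are well defined up to $H$-conjugacy.

## 3. Overconvergent descent

Put $\tilde E=W(K^{\rm perf})[1/p]=B^I$. The elements $t^j$ with $j\in\mathbb Z[1/p]\cap[0,1)$ form a basis of $K^{\rm perf}$ over $K$. So every $f\in\tilde E$ is uniquely a convergent sum $\sum_jt^j\pi_j(f)$, where the maps $\pi_j:\tilde E\to E$ are continuous and $E$-linear.

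Write $f=\sum_{i\in\mathbb Z[1/p]}c_it^i$. For $0<r<1$ put
$$\|f\|_r=\sup_i|c_i|\max(1,r^i).$$
The elements of finite norm form a Banach algebra. Let $\tilde E^\dagger$ be the union of these algebras. Then $E^\dagger=E\cap\tilde E^\dagger$.

Writing $|f|$ for the $p$-adic norm, we have $|f|\le\|f\|_{r^\varepsilon}\le\|f\|_r^\varepsilon|f|^{1-\varepsilon}$ for $0<\varepsilon<1$. Hence
$$\|f\|_r\ \text{decreases to}\ |f|\ \text{as } r\to1,\qquad f\in\tilde E^\dagger. \tag{1}$$
It follows that $\tilde E^\dagger$ is a dense subfield of $\tilde E$. With $\partial=t\,d/dt$ on $E$, we also have
$$\|\sigma f\|_r=\|f\|_{r^p},\qquad\|\partial f\|_r\le\|f\|_r,\qquad\|\pi_jf\|_r\le r^{-1}\|f\|_r.$$
Applying the $\pi_j$ to a linear relation shows that **$E$ and $\tilde E^\dagger$ are linearly disjoint over $E^\dagger$.**

**Lemma 2.** *Let $M'$ be a $\varphi^n$-module over $\tilde E^\dagger$. Let $Y\subset M'\otimes\tilde E$ be a $\varphi^n$-stable subspace whose slopes are all at least as large as all slopes of the quotient. Then $Y$ is defined over $\tilde E^\dagger$.*

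*In particular, if $z\in\tilde E$ and $\sigma^nz-z\in\tilde E^\dagger$, then $z\in\tilde E^\dagger$.*

*Proof.* Take an exterior power, enlarge $n$, and twist. We may then assume that $Y$ is a line of slope $0$ and that all slopes of $M'$ are $\le0$. Put $q=p^n$ and $\mathcal O=W(K^{\rm perf})$.

There is an $\mathcal O$-lattice stable under $\varphi^{-n}$. Choose a basis of it whose first vector spans $Y$, and approximate this basis modulo $p^2$ by a basis of $M'$. Then $Y$ is spanned by a column $(1,px)$ with $x\equiv0\bmod p$. After division by its upper left entry, which is a unit, the matrix of $\varphi^{-n}$ is
$$\begin{pmatrix}1&c\\pb&A\end{pmatrix}.$$
Here $A,b,c$ have entries in $\mathcal O\cap\tilde E^\dagger$, and $b\equiv0\bmod p$. Stability of $Y$ says
$$x=\frac{b+A\sigma^{-n}(x)}{1+pc\,\sigma^{-n}(x)}.\tag{2}$$

Replacing $x$ by $t^ax$ multiplies $b,A,c$ by $t^a,t^{a-a/q},t^{-a/q}$. So we may assume that $A\bmod p$ has no pole. Let $S_r$ be the ring $\{\|f\|_r\le1\}$. By (1), the entries of $b$, $A$ and $pc$ lie in $S_{r_0}$ for some $r_0$.

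Fix $m$. As $x\equiv0\bmod p$, its entries lie in $S_r+p^m\mathcal O$ for some $r<1$. Those of $\sigma^{-n}(x)$ then lie in $S_{r^q}+p^m\mathcal O$. By (2), those of $x$ lie in $S_{\max(r_0,r^q)}+p^m\mathcal O$. Iterating, they lie in $S_{r_0}+p^m\mathcal O$. This holds for all $m$, and $S_{r_0}$ is $p$-adically closed. So $x$ has entries in $S_{r_0}$.

For the last assertion, take $\varphi^ne_1=e_1$ and $\varphi^ne_2=e_2+(\sigma^nz-z)e_1$, and let $Y$ be spanned by $e_2-ze_1$. ∎

**Lemma 3.** *We have $P=H_{\le0}$. Thus $U=H_{<0}$ and $L=H_0$.*

*Proof.* By Chevalley's theorem there are $M'\in\langle M\rangle$ and a rank one subobject $Y\subset M'_E$ such that $P$ is the stabiliser of $\omega(Y)$ in $H$. Replace $M'$ by its smallest subobject whose base change contains $Y$. Then the $E^\dagger$-linear map $M'^\vee\to Y^\vee$ is injective. By linear disjointness, so is
$$M'^\vee\otimes_{E^\dagger}\tilde E^\dagger\to Y^\vee\otimes_E\tilde E.$$

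Let $Z$ be the summand of highest slope in $M'^\vee\otimes\tilde E$. By Lemma 2, the kernel of $Z\to Y^\vee\otimes\tilde E$ is defined over $\tilde E^\dagger$, so it is zero. Therefore $Y$ is the first step of the slope filtration of $M'_E$, and $H_{\le0}$ stabilises $\omega(Y)$. ∎

## 4. Derivations of $E$ over $E^\dagger$

Since $E^\dagger$ is dense in $E$, no non-zero derivation of $E$ over $E^\dagger$ is continuous. We construct derivations that nevertheless obey the chain rule for a large class of analytic functions.

Let $(R,R^\dagger)$ be $(E,E^\dagger)$ or $(\tilde E,\tilde E^\dagger)$. A germ $F$ of an analytic function at $x\in R^d$ is *†-analytic* if there are $\beta\ge1$, $r<1$ and $a\in(R^\dagger)^d$ with $|x-a|<1/\beta$ such that, near $x$,
$$F(X)=\sum_\alpha f_\alpha(X-a)^\alpha,\qquad\|f_\alpha\|_r\le\beta^{|\alpha|+1}.\tag{3}$$
For $d=0$, these germs are the elements of $R^\dagger$. We write $F_i=\partial F/\partial X_i$.

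We may recentre (3) at any $a'\in(R^\dagger)^d$ with $|x-a'|<1/\beta$, **keeping the same $\beta$**. Indeed, by (1) we can increase $r$ until $\|a'-a\|_r<1/\beta$. In particular, $F$ sends $R^\dagger$-points near $x$ to $R^\dagger$.

Polynomials over $R^\dagger$ are †-analytic, and the class is closed under partial derivatives. It is also closed under composition, and under inversion of maps with invertible Jacobian. To see this, compose or invert the formal series at a centre $a$ very near $x$. By the ultrametric inequality, the result satisfies a bound (3). The new constant depends only on the old constants and, for inversion, on $\|dF(a)^{-1}\|_r$. By (1), this last norm can be made at most $2|dF(x)^{-1}|$. So the new constant is independent of $a$, and we may take $a$ as near to $x$ as required.

Consequently, rational functions over $R^\dagger$ are †-analytic where they are defined. Moreover, on a smooth variety over $R^\dagger$, the $R^\dagger$-points are dense in the $R$-points.

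Call $y\in E^d$ *free* if no non-zero †-analytic germ at $y$, over $E$, vanishes at $y$.

**Lemma 4.** *Every finite tuple $x$ in $E$ can be written $x=\Psi(y)$, with $y$ free and $\Psi$ †-analytic.*

*Proof.* Choose a presentation $x=\Psi(y)$ with $y\in E^d$ and $d$ minimal. Suppose a non-zero germ vanishes at $y$. A suitable iterated derivative $F$ of it has $F(y)=0$ and, after reordering, $F_1(y)\ne0$. Inverting $(F,Y_2,\dots,Y_d)$ expresses $y$ as a †-analytic function of $(y_2,\dots,y_d)$. This contradicts minimality. ∎

Let $\mathfrak D$ be the $E$-vector space of maps $D:E\to E$ such that
$$D(F(x))=\sum_iF_i(x)\,Dx_i\tag{4}$$
for all $x\in E^d$ and all †-analytic germs $F$ at $x$. These maps are $E^\dagger$-linear derivations. By linear disjointness, each extends uniquely to a $\tilde E^\dagger$-linear derivation of the compositum $\mathcal F=E\cdot\tilde E^\dagger\subset\tilde E$.

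**Proposition 5.**

* (a) *$\mathfrak D$ is closed under brackets, and $[\partial,\mathfrak D]\subset\mathfrak D$.*
* (b) *Let $a_i,b_i\in E$. If $\sum a_iDb_i=0$ for all $D\in\mathfrak D$, then $\sum\sigma(a_i)D(\sigma b_i)=0$ for all $D\in\mathfrak D$.*
* (c) *An element of $E$ killed by $\mathfrak D$ lies in $E^\dagger$. Hence a $\mathfrak D$-stable subspace of $E^m$ is defined over $E^\dagger$.*
* (d) *Let $F$ be †-analytic over $\tilde E$ at $u\in\mathcal F^m$, and suppose $F(u)\in\mathcal F$. Then $D(F(u))=\sum F_i(u)Du_i$ for all $D\in\mathfrak D$.*

*Proof.* (a) In $[D,D'](F(x))$ the second derivatives cancel, so $[D,D']$ satisfies (4). For $F$ as in (3), put
$$F^\partial=\sum_\alpha\partial(f_\alpha)(X-a)^\alpha-\sum_iF_i\,\partial a_i.$$
This germ is †-analytic, and $(F^\partial)_i=(F_i)^\partial$. By continuity of $\partial$,
$$\partial(F(x))=F^\partial(x)+\sum_iF_i(x)\,\partial x_i.$$
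In $[\partial,D](F(x))$ the terms involving $F_i^\partial$ and $F_{ij}$ cancel, leaving $\sum F_i(x)[\partial,D]x_i$.

(b) The space $\mathfrak D$ is the dual of the $E$-vector space $\Omega$ with generators $dx$ for $x\in E$ and relations $d(F(x))=\sum F_i(x)dx_i$. Applying $\sigma$ to the coefficients and the centre of (3) gives a †-analytic germ at $\sigma x$. So $dx\mapsto d(\sigma x)$ defines a $\sigma$-linear endomorphism of $\Omega$. This proves (b).

(c) Suppose $dx_1=0$ in $\Omega$. This follows from finitely many of the defining relations. Let $x=(x_1,\dots,x_e)$ list the distinct elements occurring in them, and write $x=\Psi(y)$ with $y\in E^d$ free.

By freeness, each equation $x_j=F(x_{i_1},\dots)$ involved gives an identity of germs $\Psi_j=F(\Psi_{i_1},\dots)$. So the assignment $dx_j\mapsto\operatorname{grad}\Psi_j(y)$ respects these relations. Hence all partial derivatives of the component $\Psi_1$ vanish at $y$. By freeness they vanish identically, so $\Psi_1$ is constant. Evaluating at a nearby $E^\dagger$-point gives $x_1\in E^\dagger$.

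For the statement on subspaces, note that $\mathfrak D$ kills the reduced echelon basis of a stable subspace.

(d) Write $u=Q(x)$ and $F(u)=Q'(x)$, where $x$ is a tuple in $E$, and $Q,Q'$ are rational over $\tilde E^\dagger$ and defined at $x$. Write $x=\Psi(y)$ with $y\in E^d$ free. The germ
$$\Theta=F\circ Q\circ\Psi-Q'\circ\Psi$$
is †-analytic over $\tilde E$ and vanishes at $y$.

Expand $\Theta$ at a point of $(E^\dagger)^d$ near $y$, and apply $\pi_j$ to its coefficients. This gives a †-analytic germ over $E$. It vanishes at $y$, because $\pi_j$ is continuous and $E$-linear. By freeness it is zero. As this holds for all $j$, we get $\Theta=0$. The identity $\sum\Theta_i(y)Dy_i=0$ is the required formula. ∎

## 5. Proof of Theorem A

**The upper bound.** In $H/N(H)$ the cocharacter $\nu$ is central. So a faithful representation of this group corresponds to a direct sum of isoclinic modules over $E^\dagger$. By (F2), $I$ has finite image on it. Hence $\mathfrak i\subset\operatorname{Lie}N(H)_0$.

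For the reverse inclusion, let $\lambda$ be a linear form on $\mathfrak h_0=\operatorname{Lie}L$ that kills $\mathfrak i$. We must show
$$\lambda([\mathfrak h_{-s},\mathfrak h_s])=0\qquad(s>0).\tag{5}$$
We write $\xi_0$ for the weight zero component of a matrix $\xi$.

### Step 0. A logarithm and a frame

The subspace $\mathfrak i$ is stable under $\rho(I)$ and $\nu$, so it is an ideal of $\mathfrak h_0$. Hence an open subgroup of $\rho(I)$ acts trivially on $\mathfrak h_0/\mathfrak i$, and so does $\nu$. Therefore the connected group $L$ acts trivially on this quotient. Thus $\lambda$ is $L$-invariant.

Fix a homogeneous basis of $V$, and extend $\lambda$ linearly to all matrices. Choose $q=p^n$ such that $H$, $P$ and $\lambda$ are defined over $\mathbb Q_q$ in this basis, and $\varphi^n$ acts on the basis by the diagonal matrix $\nu(q)$ with entries $q^s$.

On a small congruence subgroup $L^1\subset L(B)$, put
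$$\ell=\lambda\circ\log .$$
By the Campbell–Hausdorff formula, $\ell$ is a homomorphism. Its differential along $L$ is $\lambda(l^{-1}dl)$. It is given by a convergent power series over $\mathbb Q_q$. So it commutes with $\sigma^n$ and with $I$, and it is †-analytic at the $\tilde E$-points of $L^1$. After extending $K$, we have $\rho(I)\subset L^1$ and $\ell\circ\rho=0$.

A *frame* is a tensor isomorphism from $\omega$ to the forgetful functor, after extension of scalars. The frames of $\langle M\rangle$ form an $H$-torsor over $E^\dagger$. Those of $\langle M_E\rangle$ form a $P$-torsor over $E$ inside it. There is a tautological frame $c$ over $B$, and $\tau(c)=c\rho(\tau)$ for $\tau\in I$.

By (F1), the frame $\operatorname{gr}(c)$ of $\langle\operatorname{gr}M_E\rangle$ is horizontal and defined over $\breve E$. In particular it does not depend on the Frobenius lift. By Hensel's lemma we can approximate it by a frame over a finite unramified extension of $E$. This lifts to a frame of $\langle M_E\rangle$, because $U$ is unipotent. So, after extending $K$, there is a frame $g$ of $\langle M_E\rangle$ **defined over $E$** of the form
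$$g=c\,b\,u,\qquad b\in L^1\cap L(\breve E),\quad u\in U(B).$$

Galois invariance of $g$ gives $\tau(b)=\rho(\tau)^{-1}b$ and $\tau(u)=u$. Thus $u$ and $cb$ are defined over $\tilde E$. Since $\ell\circ\rho=0$,
$$y:=\ell(b)\in\breve E^I=E.$$

In the frame $g$, write $\varphi^n=A\sigma^n$ and $\nabla_\partial=\partial+C$. Here $A\in P(E)$ and $C\in\mathfrak p_E:=\operatorname{Lie}P\otimes E$. Since $\operatorname{gr}(c)$ is horizontal, $C_0=b^{-1}\partial b$. Hence
$$\lambda(C_0)=\partial y.\tag{6}$$

Choose a basis of $M$ over $E^\dagger$, so that frames become matrices. For $D\in\mathfrak D$ put
$$\theta(D)=g^{-1}Dg.$$
It lies in $\mathfrak h_E$, because $g$ is a point of an $H$-torsor defined over $E^\dagger$.

### Step 1. We have $\theta(\mathfrak D)+\mathfrak p_E=\mathfrak h_E$

Let $\mathfrak a$ be the left side. Let $A^\dagger$ and $C^\dagger$ be the matrices of $\varphi^n$ and $\nabla_\partial$ in the chosen basis of $M$. They are killed by $\mathfrak D$, and
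$$gA=A^\dagger\sigma^n(g),\qquad C=g^{-1}\partial g+g^{-1}C^\dagger g.$$
Direct differentiation gives
$$\partial\theta(D)+[C,\theta(D)]=\theta([\partial,D])+DC,\tag{7}$$
$$\sigma^n(g)^{-1}D\sigma^n(g)=A^{-1}\theta(D)A+A^{-1}DA,\tag{8}$$
$$[\theta(D),\theta(D')]=\theta([D,D'])-D\theta(D')+D'\theta(D).\tag{9}$$

By (7) and Proposition 5(a), $\mathfrak a$ is stable under $\partial+\operatorname{ad}C$.

Suppose a linear form $\eta$ kills $\mathfrak a$. By Proposition 5(b), $\sigma^n(\eta)$ kills the left side of (8). It also kills $\mathfrak p_E$, which contains $A^{-1}DA$. So it kills $A^{-1}\mathfrak aA$. Comparing dimensions, $A^{-1}\mathfrak aA$ is the $E$-span of $\sigma^n(\mathfrak a)$.

Thus $g\mathfrak ag^{-1}$ is a subobject of $\operatorname{End}(M_E)$. Since $g$ is a frame of $\langle M_E\rangle$, we get $\mathfrak a=\mathfrak a'\otimes_\Lambda E$ for a $P$-stable subspace $\mathfrak a'\subset\mathfrak h$.

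In particular $D\mathfrak a\subset\mathfrak a$ and $[\mathfrak p_E,\mathfrak a]\subset\mathfrak a$. By (9), $\mathfrak a$ is a Lie algebra. The formula
$$D(g\xi g^{-1})=g\big(D\xi+[\theta(D),\xi]\big)g^{-1}$$
now shows that $g\mathfrak ag^{-1}$ is $\mathfrak D$-stable. By Proposition 5(c), it descends to a subobject of $\operatorname{End}(M)$.

So $\mathfrak a'$ is an ideal of $\mathfrak h$. It contains $\mathfrak h_0$, hence $d\nu$, hence every $\mathfrak h_s$. This proves Step 1.

### Step 2. Differentiating the relation

Define a linear form on $\mathfrak h\otimes\tilde E$ by
$$\mu(\xi)=\lambda\big((u\xi u^{-1})_0\big).$$
For $\xi\in\mathfrak p_E$ we have $\mu(\xi)=\lambda(\xi_0)$. We claim that
$$\mu(\theta(D))=Dy\qquad(D\in\mathfrak D).\tag{10}$$

By Lemma 2, the decreasing slope filtration of $M\otimes\tilde E$ is defined over $\tilde E^\dagger$. The frames of $\langle M\rangle$ that carry $(V_{\ge s})_s$ to it form an $H_{\ge0}$-torsor over $\tilde E^\dagger$. This torsor has the $\tilde E$-point $cb$. Choose a $\tilde E^\dagger$-point $g'$ close to it. Then
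$$cb=g'u'l,\qquad g=g'u'lu,\qquad u'\in H_{>0}(\tilde E),\quad l\in L^1\cap L(\tilde E).$$

The matrix $g'^{-1}g$ has entries in $\mathcal F$. So do its block triangular and block diagonal factors $u',l,u$. Since $Dg'=0$,
$$u\,\theta(D)\,u^{-1}=l^{-1}(u'^{-1}Du')\,l+l^{-1}Dl+(Du)u^{-1}.$$
The three terms have positive, zero and negative weights respectively. Hence
$$\mu(\theta(D))=\lambda(l^{-1}Dl).$$

The matrix of $\varphi^n$ in the frame $g'=c\,bl^{-1}u'^{-1}$ has entries in $\tilde E^\dagger$. Its block diagonal part is $\nu(q)m$, where
$$m=(bl^{-1})^{-1}\sigma^n(bl^{-1})\in L^1.$$
So $\ell(m)\in\tilde E^\dagger$. But $\ell(m)=\sigma^nz-z$ for $z=y-\ell(l)\in\tilde E$. By Lemma 2, $z\in\tilde E^\dagger$.

Therefore $\ell(l)=y-z$ lies in $\mathcal F$. Proposition 5(d) gives $\lambda(l^{-1}Dl)=D(y-z)=Dy$. This proves (10).

### Step 3. The form $\mu$ is a morphism of modules

By Step 1 and (10), $\mu$ maps $\mathfrak h_E$ into $E$. We check that it is horizontal, that is,
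$$\partial(\mu(\xi))=\mu(\partial\xi+[C,\xi]).$$
For $\xi\in\mathfrak p_E$ this holds because $\lambda$ kills $[\mathfrak h_0,\mathfrak h_0]$. For $\xi=\theta(D)$, equations (7), (10) and (6) show that the right side equals
$$\mu(\theta([\partial,D]))+\lambda(DC_0)=[\partial,D]y+D\partial y=\partial Dy.$$
By (10), this is the left side. These two cases suffice, by Step 1.

Let $\mathbf h\subset\operatorname{End}(M)$ be the subobject with $\omega(\mathbf h)=\mathfrak h$. Since $g=cbu$ and $\lambda$ is $L$-invariant, $\mu$ is the expression in the frame $g$ of the vector
$$\big(\xi\mapsto\lambda(\xi_0)\big)\in\omega(\mathbf h^\vee)_0.$$
This vector is fixed by a power of $\varphi$. We have just shown that it is defined over $E$ and horizontal. So it is a morphism $\mathbf h_E\to E$, and it is therefore $P$-invariant.

By Lemma 3, $\mathfrak h_{-s}\subset\operatorname{Lie}P$ for $s>0$. This gives (5), and so $\mathfrak i=\operatorname{Lie}N(H)_0$.

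Finally, an open subgroup of $\rho(I)$ lies in the algebraic group $N(H)_0$, whose dimension is $\dim\rho(I)$. So the Zariski closure of $\rho(I)$ has the same dimension as $\rho(I)$. This proves openness. ∎

## 6. Proof of Theorem B

### 6.1 Arcs

To define $\gamma^*$, lift $\gamma$ to a map from a weakly complete lift of an affine open subset of $X$ to the ring of integers of $E^\dagger$. The overconvergent Taylor isomorphism makes the base change independent of the lift, and supplies its Frobenius structure.

Let $x_1,\dots,x_d$ be étale coordinates vanishing at a smooth point. A formal curve through that point is given by
$$x_i\mapsto\sum_{j=0}^{p-1}t^ja_{ij}^p,\qquad a_{ij}\in k[[t]],\quad a_{i0}(0)=0.$$
It is a non-Pfaffian arc if the $2d$ series $x_i$ and $dx_i/dt$ are algebraically independent over $k$.

The $K$-linear map $(a_{ij}^p)\mapsto(x_i,dx_i/dt)$ is surjective. So each non-zero polynomial relation among these series is a non-zero polynomial condition on the $a_{ij}$, with coefficients in $k(t)$. All such conditions fail if the $a_{ij}$ are algebraically independent over $k(t)$. Over $\mathbb F_q$ there are countably many conditions, each of Haar measure zero.

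For a singular point, apply this on a generically étale alteration. This does not change $\kappa^{\rm sep}$.

### 6.2 The negative weights

**Lemma 6.** *If $\gamma$ is non-Pfaffian, then $H_{<0}=G_{<0}$.*

*Proof.* The group $U=H_{<0}$ is unipotent. By Chevalley's theorem it is the stabiliser in $G$ of a vector in $\omega(\mathcal M')$, for some $\mathcal M'\in\langle\mathcal M\rangle$. Since $\nu$ normalises $U$, it suffices to show that $G_{<0}$ fixes every $v\in\omega(\mathcal M')_s^U$.

The space $\omega(\mathcal M')_s^U$ is $P$-stable, so it comes from an isoclinic subobject over $E$. By (F1), $v$ is a horizontal section over $\breve E$. We show that it is already a horizontal section over $\kappa^{\rm sep}$.

Let $O$ be the Cohen ring of $\kappa^{\rm sep}$, with lifted coordinates $x_i$. Let $O'$ be the ring of integers of $\breve E$, and let $f:O\to O'$ be the lift of $\gamma$. Let $\iota:O\to W(\bar\kappa)$ be given by $x_i\mapsto[x_i]$.

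Choose a $\nabla$-stable $O$-lattice $Y$ in the value of $\mathcal M'$ on $O$. The fibres along $f$ and $\iota$ are identified by the Taylor isomorphism
$$\epsilon:Y\otimes_fW(\bar K)\to Y\otimes_\iota W(\bar K),\qquad\epsilon(f(w))=\sum_\alpha\iota(\nabla^\alpha w)\frac{\delta^\alpha}{\alpha!},$$
where $\delta_i=f(x_i)-\iota(x_i)$. For $\alpha\neq0$, the element $\delta^\alpha/\alpha!$ is divisible by $p$.

After scaling, $v\in Y\otimes_fO'$. By Dieudonné–Manin over $\bar\kappa$, we have $\epsilon(v)\in Y\otimes_\iota W(\bar\kappa)$.

Suppose $v=f(w)+p^me$ with $w\in Y$ and $e\in Y\otimes_fO'$. This holds for $m=0$. Since $\nabla v=0$, the pullback of $\nabla w$ vanishes modulo $p^m$. Pullback of differentials is injective modulo $p$, because $\gamma$ is non-Pfaffian. Hence $\nabla w\equiv0\bmod p^m$. The Taylor formula now gives, in a basis of $Y$,
$$\epsilon(v)\equiv\iota(w)+p^me\pmod{p^{m+1}}.$$
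So the coordinates of $e\bmod p$ lie in $\bar\kappa\cap K^{\rm sep}$.

This intersection is $\kappa^{\rm sep}$. Otherwise, some element of $\kappa^{\rm sep}$ that is not a $p$-th power would become one in $K^{\rm sep}$, and its non-zero differential would pull back to zero.

We can therefore correct $w$ by an element of $p^mY$ and pass from $m$ to $m+1$. In the limit, $v=f(w)$ with $\nabla w=0$, and $\epsilon(v)=\iota(w)$.

The vectors of $\omega(\mathcal M')_s$ that are horizontal sections over $O[1/p]$ form a $\operatorname{Gal}_\kappa$-stable space. Their span descends to an isoclinic subobject of $\mathcal M'$ over $\kappa$. By (F4), this space is stable under $G_{<0}$. It has a single weight, so $G_{<0}$ acts trivially on it. ∎

### 6.3 Proof of B(1)

The representation $\mathfrak g/\mathfrak h$ of $H$ corresponds to a subquotient of $\operatorname{End}(M)$. By Lemma 6, its weights are $\ge0$. Since $\psi(M)$ is isoclinic, all slopes of its limit fibre are $0$.

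Its determinant becomes constant after a finite extension, by (F2). So the sum of its weights equals the sum of its limit slopes, which is $0$. Thus all its weights vanish, and $\mathfrak h_s=\mathfrak g_s$ for every $s\neq0$. Now apply Theorem A. ∎

### 6.4 Proof of B(2)

**Lemma 7.** *Let $M'\neq0$ be an object of $\langle M\rangle$. If the lowest slope of $\psi(M')$ is at most the lowest slope of $M'_E$, then $M'$ has a subobject of rank one.*

*Proof.* Twist so that the lowest slope of $\psi(M')$ is $0$. By (F3), there is a non-zero horizontal $v\in M'\otimes\mathcal R$ with $\varphi^nv=v$, for some $n$. Put $q=p^n$.

The slopes of $M'_E$ are $\ge0$, so it has a $\varphi^n$-stable lattice. By density, $M'$ has a basis in which the matrix $A$ of $\varphi^n$ satisfies $|A|\le1$.

Write $|\cdot|_r$ for the Gauss norm at radius $r$. For $r$ near $1$, the equation $v=A\sigma^n(v)$ gives
$$|v|_{r^{1/q^m}}\le\|A\|_r^{1/q^m}\,|v|_{r^{1/q^{m-1}}}.$$
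These norms therefore stay bounded as $m\to\infty$. So $v\in M'$, and $v$ spans the required subobject. ∎

We now work over $\bar{\mathbb Q}_p$. A representation $Y$ of $H_{\bar{\mathbb Q}_p}$ is defined over a finite extension of $\Lambda$. Restriction of scalars gives a module $M_Y\in\langle M\rangle$, whose representation over $\bar{\mathbb Q}_p$ is a sum of Galois conjugates of $Y$. Up to multiplicity, its generic and limit slopes are the weights of $\nu$ and $\nu_\psi$ on $Y$.

Let $Q$ be minimal among the parabolic subgroups of $G^\circ$ containing $H$. Choose a maximal torus $\mathbb T\subset Q$ containing the image of $\nu$. Let $S\supset\mathbb T$ be the Levi factor of $Q$.

The image $\bar H$ of $H$ in $S$ lies in no proper parabolic subgroup. By the Borel–Tits theorem it is reductive. By Lemma 6, $\bar{\mathfrak h}_{<0}=\mathfrak s_{<0}$. In a reductive Lie algebra opposite weights have equal multiplicities, so $\bar{\mathfrak h}_{>0}=\mathfrak s_{>0}$.

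Since $Q\supset G_{<0}$, the unipotent radical of $Q$ has no positive weights. Therefore
$$\mathfrak h_{>0}=\mathfrak s_{>0}.\tag{11}$$

Choose positive roots of $S$ that make $\nu$ dominant, and add the negatives of the roots of the unipotent radical of $Q$. This is a positive system for $G^\circ$, and $\nu$ is dominant for it.

Let $S'=N(S)$, and let $\Delta'$ be its set of simple roots. Then $S'\subset\bar H$. By (11), Lemma 6 and Theorem A, it remains to prove that $\Delta'=\{\alpha:c_\alpha\ne0\}$.

Conjugate $\nu_\psi$ under $Q$ so that it lands in $\mathbb T$ and is dominant for $S$. The cocharacter $\nu$ is central in $S/S'$. So every irreducible representation of $S/S'$ gives an isoclinic module. By (F2), $\nu$ and $\nu_\psi$ agree on it. Hence
$$\nu-\nu_\psi=\sum_{\alpha\in\Delta'}c'_\alpha\alpha^\vee$$
for some $c'_\alpha\in\mathbb Q$.

Fix $\alpha\in\Delta'$. Choose a character $\chi$ of $\mathbb T$ with $\langle\chi,\alpha^\vee\rangle<0$ that is orthogonal to the other simple coroots of $S$. Let $Y$ be the irreducible representation of $S$ with lowest weight $\chi$. It has dimension greater than one and is irreducible under $S'$, hence under $H$. So $M_Y$ has no subobject of rank one. Lemma 7 gives $\langle\chi,\nu_\psi\rangle>\langle\chi,\nu\rangle$, that is, $c'_\alpha>0$.

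For a simple root $\beta\notin\Delta'$, we have $\langle\beta,\alpha^\vee\rangle\le0$ for all $\alpha\in\Delta'$. So $\langle\beta,\nu_\psi\rangle\ge\langle\beta,\nu\rangle\ge0$. Thus $\nu_\psi$ is already dominant for $G^\circ$. Hence $c_\alpha=c'_\alpha>0$ for $\alpha\in\Delta'$, and $c_\alpha=0$ otherwise. ∎

## 7. Finite residue fields

**Proof of Theorem C.** The group $N=N(H)$ is generated by unipotent groups, so it has no non-trivial characters. By Chevalley's theorem, there is a finite sum $T$ of modules $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$ such that $N$ is the pointwise stabiliser of $\omega(T)^N$ in $\mathrm{GL}(V)$.

We have $\omega(T)^N=\omega(T')$, where $T'$ is the largest subobject of $T$ that is a direct sum of isoclinic modules. This description is invariant under $\operatorname{Gal}(k/\mathbb F_q)$, so $T'$ descends to $K_0$. By (F2), after a finite extension of $K_0$, the module $T'$ is constant with fibre $\psi(T')$.

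Let $\tau\in\Gamma$ lift the arithmetic Frobenius. Since $T'$ is constant, $\omega(T')=\omega(\psi(T'))$. On vectors satisfying $\varphi^nv=q^sv$, the element $\tau$ acts as $\Phi^{-1}$. Therefore
$$\rho(\tau)^m\in N\iff\Phi^m\text{ is trivial on }\psi(T')\iff\Phi^m\in N.$$

The element $\rho(\tau)$ commutes with $\nu$. By Theorem A, the group $N_0$ and the Zariski closure $Z$ of $\rho(I)$ have the same identity component. So a power of $\Phi$ lies in $N$ if and only if a power of $\rho(\tau)$ lies in $Z(\mathbb Q_p)$. This says that an open subgroup of $\Gamma$ maps into $Z(\mathbb Q_p)$. As $\rho(I)$ is open in $Z(\mathbb Q_p)$ and $\Gamma$ is compact, it is equivalent to finiteness of the index.

For the second assertion, suppose $\Phi^m\in N\cdot\operatorname{im}(\nu_\psi)$. Comparing the actions on $T'$ as above gives $\rho(\tau)^m\in N_0\cdot\operatorname{im}(\nu)$. The cocharacter $\nu$ acts trivially on $V_0$. So a power of $\rho(\tau)|_{V_0}$ lies in the Zariski closure of $\rho(I)|_{V_0}$. Openness in the Zariski closure passes to images under algebraic homomorphisms, and we conclude as before. ∎

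**Proof of Corollary D.** We use the following facts about Crew's geometric monodromy group $G^{\rm geo}$ ([Cr], [DA20, §3], [DA23, §3]).

* We have $G^{\rm geo}\subset G\subset G^{\rm ar}$.
* The group $G^{\rm geo}$ is the kernel of the action of $G^{\rm ar}$ on the constant objects.
* For semisimple $\mathcal M$, the group $(G^{\rm ar})^\circ$ is reductive, with derived group $(G^{\rm geo})^\circ$.

The hypothesis on $\nu$ therefore gives $N(G)=(G^{\rm geo})^\circ$. By Theorem B(1), $N(H)=(G^{\rm geo})^\circ$, and $\mathfrak i$ is the Lie algebra of the centraliser of $\nu$ in $G^{\rm geo}$.

The group $\operatorname{Gal}_\kappa$ acts trivially on constant objects and commutes with $\nu$. So its image lies in this centraliser. Hence the compact $p$-adic Lie groups $\rho(I)\subset\rho(\operatorname{Gal}_\kappa)$ have the same dimension, and the index is finite.

The normalised Frobenius $\Phi$ is a tensor automorphism of the limit fibre functor, so it lies in $G^{\rm ar}$. If $(G^{\rm ar})^\circ$ is semisimple, a power of $\Phi$ lies in $(G^{\rm ar})^\circ=N(H)$. If the eigenvalues of $\Phi$ are roots of unity, a power of $\Phi$ is unipotent, and so lies in the derived group $N(H)$.

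In both cases $\rho(\Gamma)/\rho(I)$ is finite, by Theorem C. Since $\Gamma/I$ has open image in $\operatorname{Gal}_{\kappa_0}/\operatorname{Gal}_\kappa$, the group $\rho(\operatorname{Gal}_{\kappa_0})/\rho(\operatorname{Gal}_\kappa)$ is finite as well. ∎
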